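# Vorst's conjecture for all noetherian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a commutative noetherian ring of dimension $d$ is regular if and only if it is $K_{d+1}$-regular. Equivalently, the $K$-theory of nilpotent endomorphisms over its polynomial extensions detects every singularity in degree $d$. This proves Vorst's 1979 conjecture over all fields and answers the question of Kerz, Strunk and Tamme in mixed characteristic. No excellence hypothesis is needed. We also show that $K_2$-regular local complete intersections are regular in every characteristic.

## 1. Introduction

Blumberg, Gepner and Tabuada [BGT] showed that the noncommutative motive of the affine line corepresents the $K$-theory of endomorphisms. Tensoring with the same motive gives the $K$-theory of *nilpotent* endomorphisms:
$$\widetilde{\mathrm{Nil}}_{n-1}(A)\cong NK_n(A):=K_n(A[t])/K_n(A).$$
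These groups vanish for regular rings. This paper proves the converse.

A ring $A$ is *$K_n$-regular* if $K_n(A)\to K_n(A[t_1,\dots,t_m])$ is an isomorphism for all $m$. Vorst [Vo] conjectured that a $K_{d+1}$-regular ring of dimension $d$, essentially of finite type over a field, is regular. He proved this for $d\le1$.

### Previous results

- Cortiñas, Haesemeyer and Weibel [CHW] proved the conjecture in characteristic zero.
- Geisser and Hesselholt [GH] proved it over infinite perfect fields, assuming resolution of singularities.
- Kerz, Strunk and Tamme [KST] proved it for excellent $\mathbb Q$-algebras and for algebras of finite type over a perfect field. For excellent $\mathbb F_p$-algebras they need the residue fields to have finite $p$-rank, and their bound grows with that rank. In mixed characteristic they treat excellent rings of dimension at most $1$ whose closed points have perfect residue fields of odd characteristic. They ask whether the statement holds for all excellent rings [KST, Question D].
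- In characteristic zero, $K_2$-regularity implies normality [HW]. It implies regularity for affine local complete intersections [Sh], toric varieties [HH] and complex quotient singularities [SS].

### New results

**Theorem A.** *Let $A$ be a commutative noetherian ring that is $K_n$-regular. Then $A_{\mathfrak p}$ is regular for every prime $\mathfrak p$ of height less than $n$. In particular, a noetherian ring of dimension $d$ is regular if and only if it is $K_{d+1}$-regular.*

**Theorem B.** *Let $A$ be a singular complete intersection local ring of dimension $d$ with regular punctured spectrum. Then $NK_1(A)\ne0$ if $d$ is even, and $NK_2(A)\neq 0$ if $d$ is odd. Hence a $K_2$-regular noetherian ring whose local rings are complete intersections is regular.*

**Theorem C.** *Let $A$ be a $K_n$-regular noetherian ring of finite dimension. Then the fibre of $\mathrm{THH}(A)\to L_{\rm cdh}\mathrm{THH}(A)$ is $n$-connective. In particular, this map is an equivalence if $A$ is regular.*

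For varieties in characteristic zero, Theorem C is in [CHW, CHWW], and the last assertion of Theorem B is in [Sh]. We do not determine whether the bound $d+1$ is optimal for $d\ge2$.

### Method

The comparison of Hochschild homology with its cdh sheafification follows [CHW]. The idea of detecting classes on $\mathfrak m/\mathfrak m^2$ appears in [GH, KST]. Those proofs rely on the vanishing of differential forms above a top degree, which is unavailable here.

We replace that vanishing by a Briançon–Skoda theorem for Hochschild homology (§4). It adapts the Koszul complex argument of Lipman–Teissier [LiT] and its derived form in [MMRS]. Unlike $K$-regularity, it survives inseparable extension of the residue field. It imposes five conditions on the quadrics containing the tangent cone (§5), from which we derive a contradiction unless the ring is a complete intersection (§6).

Complete intersections are treated in §3 by taking traces of endomorphisms in the singularity category. That argument was suggested by the trace computations for matrix factorizations in [Dy, PV].

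### Conventions

$K$-theory is nonconnective. A spectrum is *$n$-connective* if $\pi_i=0$ for $i<n$. Tensor products of complexes and Hochschild homology are derived. For a sequence $y$ of ring elements, $M/\!/y$ is the tensor product of $M$ with the Koszul complex on $y$. Differential forms define Hochschild classes through the ring map $\Omega^*\to HH_*$, which carries $d$ to Connes' operator.

We use freely that $K_n$-regularity implies $K_{n-1}$-regularity and passes to localizations ([Vo], [DW], [We, V.8]).

## 2. Proof of Theorem C

Write $L$ for cdh sheafification of presheaves of spectra on noetherian schemes of finite dimension. We use the following known results.

1. A presheaf is a cdh sheaf exactly when it sends $\emptyset$ to zero and sends Nisnevich and abstract blow-up squares to pullbacks. Hence colimits of sheaves are sheaves. A presheaf whose stalks at henselian valuation rings vanish has zero sheafification. See [Voe], [EHIK, §2].
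2. Valuation rings are $K_n$-regular for all $n$ [KM, Theorem 1.3].
3. A localizing invariant $G$ is *truncating* if $G(B)\simeq G(\pi_0B)$ for all connective $\mathbb E_1$-rings $B$. Truncating invariants are cdh sheaves [LT, Theorem E].
4. For a map of connective $\mathbb E_1$-rings that is an isomorphism on $\pi_0$, relative $K$-theory agrees with relative $\mathrm{TC}$ [DGM]. Rationally it agrees with shifted relative cyclic homology [Go]. The functor $\mathrm{TC}/p$ commutes with sifted colimits of connective $\mathbb E_1$-rings [CMM, Corollary 2.15].
5. If a map of connective $\mathbb E_1$-rings has $m$-connective fibre, $m\geq1$, its relative $K$-theory is $(m+1)$-connective (Waldhausen; see [LT, §2]).
6. Naturally in a ring $B$, one has $\operatorname{colim}_N\Omega^N\widetilde K(B\oplus \Sigma^NB)\simeq\Sigma\,\mathrm{THH}(B)$ [DM].

By (4), relative $K$-theory of $\pi_0$-isomorphisms commutes with geometric realizations, since this can be checked rationally and modulo each prime.

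For a finite pointed set $T$, put
$$P(T)=\Sigma^\infty\bigvee_{m\ge0}T^{\wedge m}/\Sigma_m.$$
For a ring $B$, the ring $B\otimes P(T)$ is the polynomial ring on $T\smallsetminus *$. Extend $P$ to pointed spaces by sifted colimits. For a small stable category $\mathcal C$, put
$$\mathcal K(\mathcal C;T)=\operatorname{fib}\big(K(\mathcal C\otimes\operatorname{Perf}P(T))\to K(\mathcal C)\big).$$
Let $\mathcal N(\mathcal C;-)$ be the functor that agrees with $\mathcal K(\mathcal C;-)$ on finite pointed sets and preserves sifted colimits. There is a natural map $\mathcal N\to\mathcal K$. For a reduced functor $G$ of $T$, write $\partial G=\operatorname{colim}_N\Omega^NG(S^N)$.

**(a) $\partial\mathcal N(A)$ is $(n+1)$-connective.** Use the simplicial model $S^N=\Delta^N/\partial\Delta^N$. Then $\mathcal N(A;S^N)$ is the realization of a simplicial spectrum that vanishes in simplicial degrees below $N$. Its terms are $(n+1)$-connective by $K_n$-regularity. So the realization is $(n+1+N)$-connective.

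**(b) $L\partial\mathcal N=0$.** The presheaf $\partial\mathcal N$ is built by shifts and colimits from the presheaves $X\mapsto\operatorname{fib}(K(\mathbb A^m_X)\to K(X))$. These sheafify to zero by (1) and (2).

**(c) The cofibre of $\partial\mathcal N\to\partial\mathcal K$ is a cdh sheaf.** It is a localizing invariant. For connective $B$, the relative $K$-theory of $B\otimes P(T)\to\pi_0B\otimes P(T)$ commutes with realizations in $T$. So the cofibre is truncating, and (3) applies.

**(d) $\Sigma\,\mathrm{THH}$ is a retract of the presheaf $\partial\mathcal K$.** There are natural maps of augmented $\mathbb E_1$-rings
$$\Sigma^\infty\bigvee_{m\geq 0}T^{\wedge m}\longrightarrow P(T)\longrightarrow\mathbb S\oplus\Sigma^\infty T .$$
For $T=S^N$ the composite has $2N$-connective fibre. By (5), it becomes an equivalence after applying $\partial\widetilde K(B\otimes-)$. By (6), this gives the retraction on affine schemes. Zariski descent extends it to all schemes.

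By (b) and (c), the fibre of $\partial\mathcal K\to L\partial\mathcal K$ is $\partial\mathcal N$. By (d), the suspension of the fibre of $\mathrm{THH}\to L\mathrm{THH}$ is a retract of $\partial\mathcal N$. Now (a) finishes the proof. ∎

## 3. Proof of Theorem B

**Lemma 3.1.** *Let $\mathcal D$ be a small stable category, linear over a commutative ring $S$. Let $M\in\mathcal D$ and $\phi\in\pi_i\operatorname{End}(M)$ with $i\ge1$. If $NK_{i+1}(\mathcal D)=0$, then the image $\operatorname{tr}\phi\in HH_i(\mathcal D/S)$ of $\phi$ is zero.*

*Proof.* Let $\mathbb Z\langle g\rangle=C_*(\Omega S^{i+1})$ be the free dg algebra on a generator of degree $i$. The canonical map $S^{i+1}=B\Omega S^{i+1}\to \Omega^\infty K(\mathbb Z\langle g\rangle)$ defines a reduced class $\kappa\in K_{i+1}(\mathbb Z\langle g\rangle)$.

The Dennis trace of $\kappa$ is the class of the constant loops in the homology of the free loop space of $S^{i+1}$. Evaluation at the base point sends this class to a generator. Hence its component of weight one in $g$ is $\pm[1\otimes g]$.

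Now send $g$ to $t\phi\in\operatorname{End}(M)[t]$. The image of $\kappa$ lies in $NK_{i+1}(\mathcal D)=0$. So $[1\otimes t\phi]=0$ in $HH(\mathcal D/S)\otimes HH(\mathbb Z[t])$. The coefficient of $dt$ in this class is $\pm\operatorname{tr}\phi$. ∎

Let $(A,\mathfrak m,k)$ be as in Theorem B. Let $e\in\{0,1\}$ be congruent to $d$ modulo $2$.

**Reduction to a trace.** Let $\mathcal P$ be the category of perfect complexes supported at $\mathfrak m$. By localization, $NK(\mathcal P)\simeq NK(A)$, and $\mathcal P$ is unchanged by completion [TT]. So it suffices to prove $NK_{e+1}(\mathcal P)\ne0$ when $A=S/I$, where $(S,\mathfrak n)$ is regular local and $I\subset\mathfrak n^2$ is generated by a nonempty regular sequence.

Let $\mathcal B\subset D^b(A)$ be the thick subcategory generated by $k$, and put $\mathcal D=\mathcal B/\mathcal P$. The category $\mathcal B[t]$ is the bounded derived category of finitely generated $\mathfrak m$-power torsion $A[t]$-modules. Noetherian abelian categories have no negative $K$-groups [Sch], so dévissage gives $NK(\mathcal B)\simeq NK(k)=0$. Therefore
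$$NK_{e+2}(\mathcal D)\cong NK_{e+1}(\mathcal P).$$
By Lemma 3.1, it suffices to find $\phi\in\pi_{e+1}\operatorname{End}_{\mathcal D}(k)$ with nonzero trace.

Let $D_{\rm sg}=D^b(A)/\operatorname{Perf}A$ and $M^\vee=R\!\operatorname{Hom}_A(M,A)$. There is a cofibre sequence of $D^b(A)$-bimodules
$$M^\vee\otimes_AN\to R\!\operatorname{Hom}_A(M,N)\to R\!\operatorname{Hom}_{D_{\rm sg}}(M,N).$$
Since $k$ is a filtered colimit of objects of $\mathcal P$, it has the same endomorphisms in $\mathcal D$ and in $D_{\rm sg}$. Taking Hochschild homology with these coefficients gives a map of cofibre sequences
$$\begin{array}{ccccc}
k^\vee\otimes_Ak&\to&\operatorname{End}_A(k)&\to&\operatorname{End}_{\mathcal D}(k)\\
\downarrow\tau&&\downarrow&&\downarrow\\
R\Gamma_{\mathfrak n}HH(A/S)&\to&R\Gamma_{\mathfrak n}HH(D^b(A)/S)&\to&R\Gamma_{\mathfrak n}HH(D_{\rm sg}/S).
\end{array}$$
The vertical maps lift to $R\Gamma_{\mathfrak n}$ because the top row is $\mathfrak n$-torsion. The right one factors through the torsion complex $HH(\mathcal D/S)$.

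The map $\pi_e(k^\vee\otimes_Ak)\to\pi_e\operatorname{End}_A(k)$ is zero. For $e=1$ its target vanishes. For $e=0$, if it were nonzero then the identity of $k$ would factor through a perfect complex, and $A$ would be regular. So every class in $\pi_e(k^\vee\otimes_Ak)$ is the boundary of some $\phi$. It remains to show that $\pi_e\tau\ne0$.

**Computation of $\tau$.** Under the identification $k^\vee\otimes_Ak=HH(A/S;k\otimes_Sk^\vee)$, the map $\tau$ is induced by the evaluation map of bimodules $k\otimes_Sk^\vee\to R\Gamma_{\mathfrak n}A$.

Since $A$ is Gorenstein, $k^\vee=k[-d]$ and $R\Gamma_{\mathfrak n}A=H^d_{\mathfrak m}(A)[-d]$. The bimodule $H^d_{\mathfrak m}(A)$ is discrete. So, after shifting, evaluation factors as
$$k\otimes_Sk\to k\to H^d_{\mathfrak m}(A),$$
where the second map is the socle inclusion. Thus $\tau[d]$ is the composite
$$k\otimes_Ak\longrightarrow HH(A/S;k)\longrightarrow HH(A/S;H^d_{\mathfrak m}(A)).$$

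The first map is base change along $k\otimes_Sk\to k$. It is surjective on homotopy, because $\operatorname{Tor}^A(k,k)$ is free over the exterior algebra $\operatorname{Tor}^S(k,k)$ [Av, §6].

The algebra $HH_*(A/S)$ is the divided power algebra on the nonzero free module $I/I^2$, placed in degree $2$. So the second map is injective on homotopy, and its source is nonzero in every even degree $\geq0$. As $d+e$ is even, $\pi_e\tau\neq0$.

The last assertion of Theorem B follows by localizing at a minimal singular prime. ∎

## 4. Two vanishing theorems

Suppose Theorem A fails. Localize at a singular prime of least height $d$. The resulting ring is $K_{d+1}$-regular with regular punctured spectrum, so it is not a complete intersection, by Theorem B.

Adjoin a variable and localize at the extended maximal ideal. We obtain a $K_{d+1}$-regular local ring $(A_0,\mathfrak m_0,k_0)$ of dimension $d$ with $k_0$ infinite.

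Choose a flat local map $A_0\to(A,\mathfrak m,k)$ with $A$ complete noetherian, $\mathfrak m=\mathfrak m_0A$, and $k$ an algebraic closure of $k_0$ (EGA $0_{\rm III}$, 10.3.1). Then $A$ has dimension $d$ and is not a complete intersection. We do not claim that $A$ is $K_{d+1}$-regular.

Let $p\ge0$ be the characteristic of $k$. Choose a coefficient map $\Lambda\to A$, with $\Lambda=k$ if $p=0$ and $\Lambda$ the Witt vectors of $k$ otherwise. Write $H(-)=HH(-/\Lambda)$. Differential forms on $\Lambda$-algebras are relative to $\Lambda$.

Let $\mathcal R=\bigoplus_{w\geq0}\mathfrak m^wt^w$ be the Rees algebra, graded by the *weight* $w$. Let $\varepsilon:\mathcal R\to A$ be the map $t\mapsto1$. For $x,y,z\in\mathfrak m$, capital letters denote the elements $X=xt$, $Y=yt$, $Z=zt$. Put $O=\operatorname{Spec}\mathcal R\smallsetminus V(\mathcal R_+)$. Both $H(\mathcal R)$ and $H(O)$ are graded by weight.

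**Proposition 4.1 (Briançon–Skoda).** *Let $y=(y_1,\dots,y_m)$ be elements of $\mathfrak m$. For $i\le d$ and $w>m$, the map $\varepsilon$ factors as*
$$\pi_i(H(\mathcal R)/\!/Y)_w\longrightarrow\pi_i(H(O)/\!/Y)_w\xrightarrow{\ \rho\ }\pi_i(H(A)/\!/y).$$
*Moreover $\rho(\alpha\beta)=\varepsilon(\alpha)\rho(\beta)$ for homogeneous $\alpha\in\pi_*H(\mathcal R)$, whenever both sides are defined.*

*Proof.* Define $\mathcal R_0$ and $O_0$ from $A_0$ in the same way. Write $G(X,X')$ for the fibre of $G(X)\to G(X')$.

Let $\mathbb V$ be the relative spectrum of $\bigoplus_{w\ge0}\mathcal O(w)$ over $\mathbb P=\operatorname{Proj}\mathcal R_0$. The map $\mathbb V\to\operatorname{Spec}\mathcal R_0$ is proper and is an isomorphism over $O_0$. The preimage of $\operatorname{Spec}A_0$ is the zero section $\mathbb P$.

The map $\mathrm{THH}(\mathbb S[Z])\to\mathrm{THH}(\mathbb S[Z^{\pm1}])$ is an equivalence in positive weights. Working locally on $\mathbb P$, we get
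$$\mathrm{THH}(O_0)_{\ge1}\simeq\mathrm{THH}(\mathbb V,\mathbb P).$$
By cdh descent, we therefore have a $\mathrm{THH}(\mathcal R_0)$-linear map
$$\mathrm{THH}(O_0)_{\ge1}\to L\mathrm{THH}(\mathbb V,\mathbb P)\simeq L\mathrm{THH}(\mathcal R_0,A_0)\xrightarrow{\ \varepsilon\ }L\mathrm{THH}(A_0).$$
Its restriction to $\mathrm{THH}(\mathcal R_0)_{\geq1}$ is induced by $\varepsilon$.

Apply $-\otimes_{\mathrm{THH}(A_0)}H(A)$. By flatness, $\mathcal R$ and $O$ are the base changes of $\mathcal R_0$ and $O_0$. We obtain a commutative square of $H(\mathcal R)$-modules
$$\begin{array}{ccc}H(\mathcal R)_{\ge1}&\to&H(O)_{\ge1}\\ \downarrow&&\downarrow\\ H(A)&\to&L\mathrm{THH}(A_0)\otimes_{\mathrm{THH}(A_0)}H(A).\end{array}$$
By Theorem C, the bottom map has $(d+1)$-connective fibre.

Now apply $-/\!/Y$. The bottom map becomes an isomorphism on $\pi_i$ for $i\le d$. The Koszul generators have weights between $0$ and $m$, so in weights $w>m$ the truncations in the top row have no effect. This defines $\rho$ with the stated properties. ∎

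Let $C=\operatorname{Spec}\operatorname{gr}_{\mathfrak m}A$ be the tangent cone.

**Corollary 4.2.** *Suppose the linear parts of $y_1,\dots,y_d\in\mathfrak m$ have no common zero on $C\smallsetminus0$. Then $\varepsilon:\pi_i(H(\mathcal R)/\!/Y)_{d+1}\to\pi_i(H(A)/\!/y)$ is zero for $i\le d$.*

*Proof.* By Nakayama's lemma, the $Y_j$ have no common zero on $O$. So $H(O)/\!/Y=0$. ∎

The second theorem allows any system of parameters, but it must lie in $A_0$.

**Proposition 4.3.** *Let $y_1,\dots,y_d$ be a system of parameters of $A_0$, and let $x\in\mathfrak m_0$. Then $x\,dy_1\cdots dy_d=0$ in $\pi_d(H(A)/\!/y)$.*

*Proof.* Put $G=L\mathrm{THH}\otimes_{\mathrm{THH}(\mathbb Z)}\mathbb Z$, a cdh sheaf. By Theorem C, the map $HH(-/\mathbb Z)\to G$ is an equivalence on regular rings, and has $(d+1)$-connective fibre on $A_0$. So it suffices to prove the vanishing in $\pi_d(G(A_0)/\!/y)$.

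Let $P=\mathbb Z[x,y_1,\dots,y_d]$, mapping to $A_0$. Choose $N$ with $x^{N-1}=\sum a_iy_i$ in $A_0$. Let $\mathbb B$ be the blow-up of $\operatorname{Spec}P$ in the ideal $(x^N,y)$. It has a chart $P'=\mathbb Z[x,u_1,\dots,u_d]$ with $y_i=x^Nu_i$, and the locus $\{u=0\}$ is closed in $\mathbb B$.

For a $P$-algebra $B$, consider the Zariski sheaf $U\mapsto G(U,U\cap\{x=0\})$ on $\mathbb B\times_PB$. Let $F(B)$ be its sections with support in $\{u=0\}$. Forgetting supports and using cdh descent gives a natural $P$-linear map
$$F(B)\to G(B,B/x)\to G(B).$$

In $P'\otimes_PA_0$ we have $x^{N-1}(1-x\sum a_iu_i)=0$. So $x$ is nilpotent near $\{u=0\}$. Cdh sheaves are nil-invariant, so $F(A_0)=0$. Hence the composite $F(P)\to G(P)\to G(A_0)$ is $P$-linearly null.

Koszul duality gives $\pi_0R\!\operatorname{Hom}_P(P/y,M)=\pi_d(M/\!/y)$, and likewise for $P'$ and $u$. The form $x\,du_1\cdots du_d\in\pi_dG(P',P'/x)$ therefore defines a map
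$$P/y=P'/u\longrightarrow F(P).$$
Its composite with $F(P)\to G(P)$ is an element of $\Omega^d_{P/\mathbb Z}/(y)$.

This element is $x\,dy_1\cdots dy_d$. Indeed, the module has no $x$-torsion, so we may check this after inverting $x$. Then $P$ and $P'$ agree, and changing the Koszul generators from $u$ to $y$ multiplies the class by $x^{Nd}$.

So $x\,dy_1\cdots dy_d$ maps to zero in $\pi_d(G(A_0)/\!/y)$. ∎

## 5. Five conditions on the tangent cone

We fix the following notation.

- $V=\mathfrak m/\mathfrak m^2$, and $E=V^*$ is the tangent space. It contains $C$ and has dimension $r=d+c$. Since $A$ is not a hypersurface, $c\ge2$.
- $\pi\in V$ is the class of $p$, and $W=\ker\pi\subset E$. Thus $W^*=\Omega^1_A\otimes k$. Put $s=\dim W$, so that $s\ge r-1\ge d+1$.
- $Q\subset\operatorname{Sym}^2V$ is the space of quadrics in the ideal of $C$. The polar form of a quadric $q$ is $b_q(\xi,\eta)=q(\xi+\eta)-q(\xi)-q(\eta)$. We also view $b_q$ as a map $E\to V$.
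- $\xi^\perp=\{\eta\in E: b_q(\xi,\eta)=0\text{ for all }q\in Q\}$.

If $\pi=0$, choose $g\in\operatorname{Sym}^2V$ representing the class of $p$ in $\mathfrak m^2/\mathfrak m^3$. Define
$$D_\xi=\begin{cases}\xi^\perp\cap W&\text{if }\pi\ne0,\\ \{\eta\in\xi^\perp: b_g(\xi,\eta)=0\}&\text{if }\pi=0.\end{cases}$$
The data $V,\pi,Q,g$ may all be taken to be defined over $k_0$. *Rational* means defined over $k_0$.

For a subspace $U\subset E$, let $A_U$ be the quotient of $A/\mathfrak m^2$ with tangent space $U$. If the $y_i$ vanish on $U$, there is a map $H(A)/\!/y\to H(A)\otimes_AA_U$.

We detect classes by cap product. Given $\Lambda$-derivations $\partial_1,\dots,\partial_j$ from $A$ to an $A$-algebra $B$, cap product gives a map
$$\pi_j(H(A)\otimes_AB)\to B,\qquad a\,dz_1\cdots dz_j\mapsto a\det(\partial_iz_l).$$

**Lemma 5.1.** *Let $y$ be a sequence in $\mathfrak m$.*

*(a) Suppose $y$ vanishes on $\xi\neq0$. Let $\eta_1,\dots,\eta_d\in D_\xi$ and $x,z_1,\dots,z_d\in\mathfrak m$ satisfy $x(\xi)\ne0$ and $z_i(\eta_j)=\delta_{ij}$. Then $x\,dz_1\cdots dz_d\ne0$ in $\pi_d(H(A)/\!/y)$.*

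*(b) Suppose $y$ vanishes on $u_0,\dots,u_d\in W$. If $\alpha\in\Omega^d_A$ is zero in $\pi_d(H(A)/\!/y)$, then $d\alpha(u_0,\dots,u_d)=0$ in $k$.*

*Proof.* (a) Write $A=\Lambda[[x_1,\dots,x_s]]/I$, where the $x_i$ give a basis of $W^*$.

If $\pi\neq0$ or $p=0$, then $I$ lies in the square of the maximal ideal, and the quadratic parts of its elements lie in $Q$. Otherwise $I$ is generated by one element $p-\tilde g$, where $\tilde g\in(x_1,\dots,x_s)^2$ lifts $g$, and by elements of $(x_1,\dots,x_s)^2$ with quadratic part in $Q$.

In either case, take a constant vector field lifting $\eta\in D_\xi$. By the definition of $D_\xi$, it sends $I$ to zero in $A_{k\xi}$. So it defines a derivation $A\to A_{k\xi}$. Cap product with the $d$ derivations obtained this way sends our class to $x\neq0$.

(b) Let $U$ be the span of the $u_i$. The class of $\alpha$ vanishes in $\pi_dH(A_U)$. Apply Connes' operator, and then cap with the derivations $u_i:A_U\to k$. ∎

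**Proposition 5.2.** *The following hold.*

**(C1)** *If $\xi\in E\smallsetminus C$, then $\dim D_\xi\le d-1$.*

**(C2)** *If $\xi\ne0$ is rational, then $\dim D_\xi\le d$.*

**(C3)** *$s\le2d$. In particular $d\ge1$ and $c\le d+1$.*

**(C4)** *Let $U\subset E$ be a subspace of codimension $d-1$ with $\dim(C\cap U)=1$. Let $\Gamma$ be the scheme $(C\cap U)\smallsetminus0$. If $\theta\in\bigwedge^dV$ maps to zero in $\Omega^d_{C/k}\otimes\mathcal O_\Gamma$, then $\theta|_W=0$.*

**(C5)** *Let $q,q'\in Q$ and $u_0,\dots,u_d\in W$. Let $\Delta$ be the cofactor matrix of $(b_q(u_i,u_j))$. Then*
$$\sum_iq'(u_i)\Delta_{ii}+\sum_{i<j}b_{q'}(u_i,u_j)\Delta_{ij}=0.$$

*Proof of (C1).* Since $\xi\notin C$, we can choose $y$ as in Corollary 4.2 and vanishing on $\xi$. Every form $x\,dz_1\cdots dz_d$ with $x,z_i\in\mathfrak m$ is the image of $X\,dZ_1\cdots dZ_d$, which has weight $d+1$. So it vanishes in $\pi_d(H(A)/\!/y)$. If $\dim D_\xi\ge d$, this contradicts Lemma 5.1(a).

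*Proof of (C2).* Otherwise there are rational $\eta_1,\dots,\eta_d\in D_\xi$ that are independent modulo $\xi$. Choose $x,y_i\in\mathfrak m_0$ with $x(\xi)\ne0$, $y_i(\xi)=0$ and $y_i(\eta_j)=\delta_{ij}$. By prime avoidance, we can alter the $y_i$ by elements of $\mathfrak m_0^2$ so that they form a system of parameters. Then Proposition 4.3 contradicts Lemma 5.1(a).

*Proof of (C3).* Take $y$ as in Corollary 4.2. If $s\ge2d+1$, then $y$ vanishes on independent vectors $u_0,\dots,u_d\in W$. Choose $x_i\in\mathfrak m$ with $x_i(u_j)=\delta_{ij}$. The form $x_0\,dx_1\cdots dx_d$ vanishes by Corollary 4.2, contradicting Lemma 5.1(b).

*Proof of (C4).* Let $y=(y_1,\dots,y_{d-1})$ cut out $U$. Choose $z\in\mathfrak m$ whose linear part vanishes nowhere on $\Gamma$. Then $H(O)/\!/Y=H(\mathcal R[1/Z])/\!/Y$. Proposition 4.1 and cap product give a map
$$\psi:\big(\Omega^d_{\mathcal R[1/Z]}\big)_d\xrightarrow{\ \rho\ }\pi_d(H(A)/\!/y)\longrightarrow\textstyle\bigwedge^dW^*,$$
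which sends $dX_1\cdots dX_d$ to $(x_1\wedge\dots\wedge x_d)|_W$.

We have $\mathcal R[1/Z]/(z)=(\operatorname{gr}_{\mathfrak m}A)[1/Z]$. So the kernel of $\Omega^d_{\mathcal R[1/Z]}\to\Omega^d_{C/k}\otimes\mathcal O_\Gamma$ is spanned by multiples of the $Y_i$, of $z$, and of $dz$. The map $\psi$ kills the first two kinds. For a $(d-1)$-form $\beta$ of weight $d$, we have
$$\rho(dz\wedge\beta)=dz\cdot\rho(\beta)=\rho(dZ\wedge\beta)=z\,\rho(Z^{-1}dZ\wedge\beta).$$
So $\psi$ kills the third kind too, and the claim follows.

*Proof of (C5).* By density, we may assume the $u_i$ are independent. Choose minimal generators $x_0,\dots,x_{r-1}$ of $\mathfrak m$ with $x_i(u_j)=\delta_{ij}$. Put $y=(x_{d+1},\dots,x_{r-1})$. By (C3), this sequence has $c-1\le d$ terms.

Lift $q$ and $q'$ to relations $\sum_{i\le j}a_{ij}x_ix_j=0$ and $\sum_{i\le j}a'_{ij}x_ix_j=0$ in $A$. The same relations hold among the $X_i$ in $\mathcal R$. Differentiating the first gives $\sum_iX_i\phi_i=0$, where
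$$\phi_i=\sum_{j\ge i}(a_{ij}\,dX_j+X_j\,da_{ij})+\sum_{j\le i}a_{ji}\,dX_j .$$
Each $\phi_i$ has weight one, and $\varepsilon(\phi_i)(u_j)=b_q(u_i,u_j)$ for $i,j\leq d$. For $0\le j\le d$, put
$$\omega_j=(-1)^j\phi_0\cdots\widehat{\phi_j}\cdots\phi_d.$$

We first show that on $O$ all the $\omega_j$ are multiples of one class. Let $P=\mathbb Z[X_0,\dots,X_d]$ and $\mathfrak x=(X_0,\dots,X_d)$. Let $M$ be the cokernel of the map $P\to P^{d+1}$ given by $(X_0,\dots,X_d)$.

The complex $\mathcal H=H(\mathcal R)/\!/Y$ is a simplicial commutative $P$-algebra, and $\sum_{i\le d}X_i\phi_i=0$ in $\pi_1\mathcal H$. So the $\phi_i$ define a $P$-linear map $M[1]\to\mathcal H$. This induces
$$L\textstyle\bigwedge^dM\,[d]\simeq L\!\operatorname{Sym}^d(M[1])\longrightarrow\mathcal H .$$
By [Il, I.4.3], $L\bigwedge^dM$ is the truncated Koszul complex $P\to P^{d+1}\to\dots\to\bigwedge^dP^{d+1}$, which resolves $\mathfrak x$. We thus have a map $\mathfrak x[d]\to\mathcal H$ sending $X_j$ to $\omega_j$.

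The elements $X_0,\dots,X_d$ have no common zero on $O\cap V(Y)$. Hence the composite $\mathfrak x[d]\to H(O)/\!/Y$ extends to $P[d]$. In other words, there is $\beta\in\pi_d(H(O)/\!/Y)$ with $\omega_j=X_j\beta$ for all $j$.

Now consider the $d$-form of weight $d+1$
$$\alpha=\sum_{0\le i\le j\le d}a'_{ij}X_i\,\omega_j .$$
Its image in $\pi_d(H(O)/\!/Y)$ is $\big(\sum_{i\le j\le d}a'_{ij}X_iX_j\big)\beta$. This is zero, because the coefficient lies in $(Y)$. By Proposition 4.1, $\varepsilon(\alpha)=0$ in $\pi_d(H(A)/\!/y)$.

Lemma 5.1(b) then gives $\sum_{i\le j\le d}a'_{ij}\Delta_{ij}=0$ in $k$. This is (C5). ∎

## 6. Proof of Theorem A

We now derive a contradiction. *General* means lying in a suitable dense open set.

We need one observation about kernels. Let $E'$ be $E$ or $W$. Over the open subset of $Q$ where $b_q|_{E'}$ has maximal rank, the kernels form a vector bundle. Its tangent space at $(q,\xi)$ is
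$$\{(\dot q,\dot\xi)\in Q\times E' : b_{\dot q}(\xi,-)+b_q(\dot\xi,-)=0\text{ on }E'\},\tag{6.1}$$
and this surjects onto $Q$. Evaluating on a second kernel vector shows that the kernel is *isotropic*, meaning that every $b_{\dot q}$ vanishes on it.

### Step 1. First consequences

*(a) No nonzero $\xi\in E$ satisfies $W\subset\xi^\perp$.*

Such vectors form a rational subspace. A nonzero rational member would have $\dim D_\xi\ge r-1\ge d+1$, contradicting (C2).

*(b) The forms $b_q|_W$, for $q\in Q$, span a space of dimension at least two.*

Otherwise any $\xi\in W\smallsetminus C$ has $\dim D_\xi\ge r-2\ge d$, contradicting (C1).

*(c) If $\pi\neq0$, every isotropic subspace of $W$ of dimension at least $d$ lies in $C$.*

This follows at once from (C1).

*(d) Let $q\in Q$ and $\xi\in W$ with $b_q(\xi,\xi)=0$. Suppose $\xi$ is $b_q$-orthogonal to a $d$-dimensional subspace of $W$ on which $b_q$ is nondegenerate. Then $q'(\xi)=0$ for all $q'\in Q$.*

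Apply (C5) with $u_0=\xi$ and a basis of that subspace. The only nonzero cofactor is $\Delta_{00}$.

### Step 2. If $s\ge d+2$, every $b_q|_W$ has rank at most $d$

Suppose $b_q|_W$ has rank at least $d+1$.

First let $p=2$ and $d$ be even. The form is alternating, so its rank is at least $d+2$. Then every $\xi\in W$ satisfies the hypothesis of 1(d). So $q|_W=0$, which is absurd.

In all other cases, $b_q$ is nondegenerate on a general $(d+1)$-dimensional subspace $U\subset W$. Take a basis $u_0,\dots,u_d$ of $U$, and let $\xi\in W$ be $b_q$-orthogonal to $U$.

Replace $u_i$ by $u_i+\lambda\xi$ in (C5). The matrix $\Delta$ is unchanged modulo $\lambda^2$, so the coefficient of $\lambda$ gives
$$b_{q'}\Big(\xi,\sum_j\Delta_{ij}u_j\Big)=0 .$$
Since $\Delta$ is invertible, $b_{q'}(\xi,U)=0$ for all $q'\in Q$.

Applying this to $\xi\in\ker(b_q|_W)$ and using 1(a), we see that $b_q|_W$ is nondegenerate. Write $b_{q'}=b_q(-,T-)$ on $W$. Then $T$ preserves a general $(d+1)$-dimensional subspace, hence all of them. Since $d+1<s$, the operator $T$ is a scalar. This contradicts 1(b).

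### Step 3. The kernel of a general quadric

*Let $q\in Q$ be general, and let $N_q\subset E$ be the kernel of $b_q$. Suppose that $b_q$ has rank at most $d$, or that $c\le d-1$. Then $\pi\ne0$, $N_q\subset W$, and $\dim(N_q\cap C)=d-1$.*

By 1(a), $N_q$ contains no $d$-dimensional component of $C$. So $\dim(N_q\cap C)\le d-1$.

Call a subspace $U\subset E$ of codimension $d-1$ *admissible* if $\dim(C\cap U)=1$ and $C\cap U\cap N_q=\{0\}$. We claim that every admissible $U$ satisfies
$$0\ne\pi\in b_q(U).\tag{6.2}$$

By hypothesis, $\dim b_q(U)\le d$. If (6.2) fails, we can enlarge $b_q(U)$ to a $d$-dimensional subspace $B\subset V$ that injects into $W^*$. On $\Gamma$, the form $dq$ is a nowhere vanishing section of $B\otimes\mathcal O_\Gamma$, and it maps to zero in $\Omega^1_{C/k}\otimes\mathcal O_\Gamma$. So $\bigwedge^dB$ maps to zero in $\Omega^d_{C/k}\otimes\mathcal O_\Gamma$. This contradicts (C4), and the claim follows.

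A general $U$ is admissible. Hence $0\neq\pi=b_q(e)$ for some $e\in E$, and so $N_q\subset W$.

Suppose $\dim(N_q\cap C)\le d-2$. A general linear form $y$ vanishing on $N_q$ is nonzero at $e$, and vanishes on no $d$-dimensional component of $C$. A general subspace $U$ of codimension $d-2$ in $\ker y$ is then admissible. It misses $e+N_q$, contradicting (6.2). This proves Step 3.

If $\pi=0$, then $W=E$ and $s\ge d+2$, so Steps 2 and 3 contradict each other. This already proves the theorem for rings containing a field.

**From now on $\pi\ne0$**, so $s=d+c-1$ and $D_\xi=\xi^\perp\cap W$.

### Step 4. We have $c=2$

Suppose instead that $s\ge d+2$. For general $q$, let $N'_q=\ker(b_q|_W)$ and $\ell=\dim N'_q$. By Step 2, $\ell\ge s-d\geq 2$.

We claim that $\ell\ge d-1$ and that all quadrics of $Q$ vanish on $N'_q$. There are three cases.

- If $\ell\ge d$, apply 1(c).
- If $\ell\le d-1$ and $c\le d-1$, Step 3 gives $\dim(N'_q\cap C)\geq d-1$. So $\ell=d-1$ and $N_q'\subset C$.
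- If $\ell\le d-1$ and $c\ge d$, then $s\ge2d-1$. So $\ell=d-1$ and $b_q|_W$ has rank $d$. Apply 1(d).

Since $k_0$ is infinite, we can choose a rational general $q$ and a rational $0\ne\xi\in N'_q$. In (6.1) with $E'=W$, the vectors $\dot\xi$ form a space of dimension $\ell+(s-\dim D_\xi)$. They all lie in $D_\xi$, because the bundle of kernels maps into the zero scheme of $Q$. By (C2),
$$d-1+s\le\ell+s\le2\dim D_\xi\le2d .$$
So $s\le d+1$, a contradiction. Hence $c=2$ and $s=d+1$.

### Step 5. We have $d=2$

Suppose $d=1$. Then (C5) with $q'=q$ says that $b_q|_W$ is degenerate for every $q$. A linear space of degenerate polar forms on a plane has dimension at most one. This contradicts 1(b).

Suppose $d\ge3$. Then Step 3 applies. Together with 1(c), it shows that for general $q$ the space $N_q$ has dimension $d-1$ and lies in $C\cap W$.

Let $\Pi\subset C\cap W$ be the closure of the union of these spaces. It is irreducible. By 1(a), $N_q$ is not constant, so $\dim\Pi=d$. Thus $\Pi$ is a hypersurface in $W$. By 1(b) it lies on two independent quadrics, so it is a hyperplane.

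The maps $b_q:\Pi\to V$ form a linear space of maps of rank at most one. Such a space has either a common kernel of codimension one or images in a common line $kv$. The first case contradicts 1(a).

In the second case, $\dim\ker v>d$, so we can choose $\xi\in\ker v\smallsetminus C$. Then $\Pi\subset D_\xi$, contradicting (C1).

### Step 6. The case $d=2$, $r=4$, $s=3$

The zero scheme of $Q$ has dimension two. Otherwise it contains a point $\xi\notin C$ at which its tangent space $\xi^\perp$ has dimension at least three, contradicting (C1).

So we can choose $y_1,y_2\in\mathfrak m$ whose linear parts are independent on $W$ and have only the origin as a common zero on that scheme. Corollary 4.2 applies to $y=(y_1,y_2)$.

**(i) No nonzero linear combination $l$ of $y_1,y_2$ in $V$ satisfies $\pi l\in Q$.**

Otherwise $\pi$ is zero in the local ring of $C$ at the generic point of every two-dimensional component. Each such component therefore lies in $W$.

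By 1(b), there is then only one such component. It is a plane $\{v=0\}\subset W$, and $Q|_W$ contains $vv'$ for some $v'$ not proportional to $v$ on $W$. So $v$ is also zero in the local ring at the generic point.

For general $U$, every form $dv\wedge dx$ with $x\in V$ now vanishes on $\Gamma$. This contradicts (C4).

**(ii) The sequence $y$ is regular.**

Let $ay_1+by_2=0$. Then $a,b\in\mathfrak m$, and $(at,bt)$ is a Koszul $1$-cycle of weight two over $\mathcal R$. For $x\in\mathfrak m$, its product with $dX$ has degree two and weight three. So $\varepsilon$ kills this product, by Corollary 4.2.

Apply the canonical map $H(A)\to\Omega^1_A[1]$. We find $\nu\in\Omega^1_A$, depending on $x$, with
$$a\,dx=-y_2\nu,\qquad b\,dx=y_1\nu.$$
Differentiate and pass to $\bigwedge^2W^*$. Writing bars for classes in $W^*$, we get
$$\bar a\wedge\bar x=-\bar y_2\wedge\bar\nu,\qquad\bar b\wedge\bar x=\bar y_1\wedge\bar\nu .$$

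Since $x$ is arbitrary and $\dim W=3$, the first equation gives $\bar a\in k\bar y_2$. After changing $(a,b)$ by a Koszul boundary, we may assume $\bar a=0$. Then $\bar\nu\in k\bar y_2$ for every $x$, and the second equation forces $\bar b=0$.

So the classes of $a$ and $b$ in $V$ are multiples of $\pi$. By (i) they are zero. Thus $(at^2,bt^2)$ is a cycle of degree one and weight three over $\mathcal R$. By Corollary 4.2 and the retraction $H(A)\to A$, the cycle $(a,b)$ is a boundary. Hence $H_1(y;A)=0$.

**(iii) A nonzero map.**

Put $\bar A=A/(y)$, with maximal ideal $\bar{\mathfrak m}$. It has embedding dimension two, and the ideal of its tangent cone contains two coprime quadrics. So its length is at most four, with equality only if it is a complete intersection. By (ii), equality would make $A$ a complete intersection. Therefore
$$\bar{\mathfrak m}\cong k^2,\qquad \mathfrak m^2=(y)\mathfrak m .$$
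It follows that $\operatorname{Tor}^A(k,k)$ has Poincaré series $(1+\lambda)^2/(1-2\lambda)$.

Put $T_i=HH_i(A/\Lambda;k)$. We have
$$HH(A/\Lambda;k)=(k\otimes_Ak)\otimes_{k\otimes_\Lambda k}k .$$
The algebra $\operatorname{Tor}^A(k,k)$ is free over $\bigwedge V$ [Av, §6]. Hence it is free over $\operatorname{Tor}^\Lambda(k,k)$, the exterior algebra on $\pi$. So $\operatorname{Tor}^A_i(k,k)\to T_i$ is surjective, and $T_*$ has series $(1+\lambda)/(1-2\lambda)$. In particular $\dim T_2=6$ and $\dim T_3=12$.

Consider the exact sequence
$$HH_3(A/\Lambda;\bar A)\to T_3\to\bar{\mathfrak m}\otimes_k T_2\xrightarrow{\ \gamma\ }HH_2(A/\Lambda;\bar A).$$
The first map is nonzero, since $\bigwedge^3W^*\ne0$ is detected by cap product. Both middle terms have dimension $12$. So $\gamma\ne0$.

**(iv) The map $\gamma$ is zero.**

Let $\mathfrak M=\varepsilon^{-1}(\mathfrak m)\subset\mathcal R$. With underived tensor products, we have
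$$\operatorname{Tor}_2^A(k,k)=\ker(\mathfrak m\otimes_A\mathfrak m\to\mathfrak m),$$
and likewise for $(\mathcal R,\mathfrak M)$. An element $\sum a_i\otimes b_i$ of this kernel lifts to $\sum a_it\otimes b_it$. So every class in $T_2$ comes from a class of weight two in $HH_2(\mathcal R/\Lambda;k)$.

Since $\mathfrak m^2=(y)\mathfrak m$, the weight-one part $\bar{\mathfrak m}t$ of $\mathcal R/(Y)$ is a submodule killed by $\mathfrak M$. Hence every element in the image of $\gamma$ comes from $HH_2(\mathcal R/\Lambda;\mathcal R/(Y))_3$.

The obstruction to lifting such a class to $\pi_2(H(\mathcal R)/\!/Y)_3$ lies in the Koszul homology group $H_1(Y;\mathcal R)_3$. This group is the middle homology of
$$\mathfrak m\to\mathfrak m^2\oplus\mathfrak m^2\to\mathfrak m^3 .$$
It vanishes. Indeed, by (ii) a cycle has the form $(-hy_2,hy_1)$, and $h\in\mathfrak m$ because $y_1\notin\mathfrak m^2$.

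So every element in the image of $\gamma$ comes from $\pi_2(H(\mathcal R)/\!/Y)_3$. By Corollary 4.2, $\gamma=0$.

This contradicts (iii) and proves Theorem A. ∎
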